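\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cv}{\mathbb{C}_v}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Berk}{\mathsf{P}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\hh}{\hat{h}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Wr}{\mathrm{Wr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}
\title{Eventual stability and the $p$-adic periods of backward orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the iterates of a rational function $f$ over a number field factor. Suppose that $f$ is not a power, Chebyshev, or Latt\`es map and that its Lyapunov exponent is negative at one finite place. We show that for every nonperiodic point $a$, the number of irreducible factors of $f^n(x)-a$ is bounded independently of $n$. Every postcritically finite map has such a place. We deduce the eventual stability conjecture of Jones and Levy for all postcritically finite maps, except at preperiodic points of the three families above, where it is known that it can fail. We also deduce Sookdeo's conjecture on integral points in backward orbits for all postcritically finite maps.

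The main tool is a period attached to a backward orbit, which we define using Witt vectors.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field with absolute Galois group $G_K=\Gal(\Kb/K)$. Let $f\in K(x)$ be a rational function of degree $d\geq 2$, let $f^n$ denote its $n$-th iterate, and let $a$ be a point of $\PP(K)$. By a \emph{branch} over $a$ we mean a sequence $\bx=(x_0,x_1,\dots)$ with $x_0=a$ and $f(x_{n+1})=x_n$. The branches over $a$ form a profinite set on which $G_K$ acts.

The pair $(f,a)$ is \emph{eventually stable} if the number of irreducible factors over $K$ of the numerator of $f^n(x)-a$ is bounded independently of $n$. (For $a=\infty$, use the denominator of $f^n$.) This is impossible when $a$ is periodic. When $a$ is not periodic, it is equivalent to either of the following conditions, by \cite[props.\ 2.1, 2.2]{JL}:
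\begin{enumerate}
\item every $G_K$-orbit of branches over $a$ is open,
\item there is a $c>0$ such that $[K(x):K]\geq cd^n$ for all $n$ and all $x\in f^{-n}(a)$.
\end{enumerate}
For example, $(x^d,2)$ is eventually stable over $\Q$ by Eisenstein's criterion.

Jones and Levy \cite[conj.\ 1.2]{JL} conjectured that $(f,a)$ is eventually stable whenever $a$ is not periodic. Tucker and Zhu \cite{TZ} recently observed that an exception must be made: $x^{6^n}+1$ has $n+1$ irreducible factors over $\Q$, although $-1$ is not periodic under $x^6$. Let us call $f$ \emph{special} if it is a Latt\`es map or is conjugate to $x^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Special maps are governed by Kummer theory, and so the substance of the conjecture is the following question:
\begin{enumerate}
\item[(Q1)] If $f$ is not special and $a$ is not periodic, is $(f,a)$ eventually stable?
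\end{enumerate}

The closest earlier result is that of Jones and Levy \cite[thm.\ 1.3]{JL}. They give a positive answer when $f$ has good reduction at a prime above $p$ and the reduction is a M\"obius transformation composed with a power of the Frobenius map. In particular, $d$ must be a power of $p$. There are also results under a local condition on the base point. See Hamblen--Jones--Madhu \cite{HJM} for unicritical polynomials, and Ingram \cite{Ingram} for polynomials with a base point which escapes at a suitable finite place. These arguments all use a place at which the preimages of $a$ lie in a single residue disc.

In this paper we answer (Q1) for all \emph{postcritically finite} maps, the ones whose critical points all have finite forward orbits.

\begin{thm}\label{thm:pcf}
Let $f$ be postcritically finite, and let $a\in\PP(K)$ be a nonperiodic point. If $f$ is special, assume further that $a$ is not preperiodic. Then $(f,a)$ is eventually stable.
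\end{thm}

The proof uses only one consequence of postcritical finiteness. For a place $v$ of $K$, let $\mu_v$ be the equilibrium measure of $f$ on the Berkovich projective line at $v$, and let $f^\#$ be the norm of the derivative of $f$ in the chordal metric. The \emph{Lyapunov exponent} at $v$ is
$$
\chi_v=\int\log f^\#\,d\mu_v .
$$
It is positive at the infinite places. If $f$ is postcritically finite, the weighted sum of all the $\chi_v$ is zero, and so $\chi_v<0$ at some finite place. (See section~\ref{sec:pcf}.) Our main result is then the following:

\begin{thm}\label{thm:main}
Suppose that $f$ is not special and that $\chi_v<0$ for some finite place $v$. Then $(f,a)$ is eventually stable for every nonperiodic point $a\in\PP(K)$.
\end{thm}

For example, if $f$ has good reduction at $v$, then $\mu_v$ is the point mass at the Gauss point, and $\chi_v<0$ holds exactly when the reduction is inseparable. So theorem~\ref{thm:main} replaces the purely inseparable reduction of Jones and Levy by an arbitrary inseparable one, such as that of $x^6+x^2+1$ at $2$. But good reduction is not needed. If $f$ is a polynomial with escape rate function $\mathcal{G}_v$, then $\chi_v=\log|d|_v+\sum_c \mathcal{G}_v(c)$, where $c$ runs over the finite critical points with multiplicity. Thus the theorem also applies to every nonspecial polynomial whose critical orbits are bounded at one place dividing $d$.

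Recall that, for a finite set $S$ of places containing the infinite ones, a point is \emph{$S$-integral relative to $b\in\PP(K)$} if it does not meet $b$ modulo any prime of $\Kb$ outside $S$. Part (1) of the next statement is Sookdeo's conjecture \cite[conj.\ 1.2]{Sookdeo} for these maps. Part (2) is the bound predicted by the dynamical Lehmer conjecture, along one backward orbit.

\begin{corollary}\label{cor:sookdeo}
Suppose that $\chi_v<0$ for some finite place $v$, for instance that $f$ is postcritically finite. Let $a\in\PP(K)$ be any point, and put $O^-=\bigcup_n f^{-n}(a)$.
\begin{enumerate}
\item If $b\in\PP(K)$ is not preperiodic, then only finitely many points of $O^-$ are $S$-integral relative to $b$.
\item If $a$ is not preperiodic, then there is a $c>0$ such that the canonical height satisfies $\hh(x)\geq c/[K(x):K]$ for all $x\in O^-$.
\end{enumerate}
\end{corollary}

Here is an outline of the proof of theorem~\ref{thm:main}. Because $\chi_v<0$, almost every conjugate of a given branch is contracted by $f$ at $v$. If we lift $x_n$ to the first-order thickening of $\Cv$ given by Witt vectors and apply $f^n$, we then get a convergent sequence of lifts of $a$. We call its limit the period of the branch. When the period differs from the constant lift $a$, there is a substitute for Eisenstein's criterion: the points of $f^{-n}(a)$ which are near enough to $x_n$ are conjugate to it (theorem~\ref{thm:local}). Equidistribution spreads this local information along the components of the curves $f^m(x)=f^m(y)$. A theorem of Pakovich \cite{Pakovich} then shows that the components we reach generate the relation $f(x)=f(y)$. The remaining difficulty is that the period might equal $a$, which is what happens at $2$ in the example of Tucker and Zhu. We rule this out, almost surely, by showing that periods separate the generic branches of a nonspecial map (theorem~\ref{thm:separation}).

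Several of the ingredients have a history. Periods are defined by such limits for formal groups and abelian varieties, following Fontaine and Colmez \cite{Fontaine}\cite{Colmez}, and the same limits are used for iterates of Frobenius lifts by Cais--Davis \cite{CD} and Berger \cite{Berger}. The discs in section~\ref{sec:local} are those of the ramification theory of Abbes--Saito \cite{AS}, and the expansions there go back to Mac Lane \cite{MacLane}. Lemma~\ref{lem:ax} is a quantitative form of a calculation familiar from Hyodo's work \cite{Hyodo}. For the relation between Lyapunov exponents and the nonclassical points of the Julia set, see Jacobs \cite{Jacobs}.

We do not obtain an effective bound on the number of factors. Nor do we answer (Q1) for maps with $\chi_v\geq 0$ at every place.

\part{Contraction and periods}

\section{Negative Lyapunov exponents}

The notation below is in force through section~\ref{sec:global}:
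\begin{align*}
v &= \text{a finite place of $K$, above $p$, such that $\chi_v<0$}\\
k,\ \OO,\ \pi,\ \mathbb{F} &= \text{the field $K_v$, its integers, a uniformizer, the residue field}\\
\Cv &= \text{a completed algebraic closure of $k$, with $|p|=1/p$}\\
\Berk &= \text{the Berkovich projective line over $\Cv$}\\
\mu,\ J &= \text{the equilibrium measure of $f$ on $\Berk$, and its support}\\
F &= \text{a homogeneous lift $(F_0,F_1)$ of $f$ with coefficients in $\OO$}\\
c_0 &= \text{the absolute value of the resultant of $F$.}
\end{align*}
We fix a $K$-embedding $\Kb\subset\Cv$. The measure $\mu$ satisfies $f_*\mu=\mu$ and $f^*\mu=d\mu$. The set $J$ is completely invariant and contains no exceptional point. For every probability measure $\rho$ giving no mass to the exceptional points, of which there are at most two, $d^{-n}(f^n)^*\rho$ tends to $\mu$. See \cite[thm.\ A]{FRL2} or \cite{BR}.

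\subsection{} \emph{Test fields.}
A \emph{test field} is a complete, algebraically closed valued extension $C$ of $\Cv$. For a projective variety $V$ over $\Kb$, write $V^\an$ for its Berkovich space over $\Cv$. It is compact and metrizable. Every point of $V(C)$ determines a point of $V^\an$, and all points of $V^\an$ arise in this way.

If $x,y\in\PP(C)$ are represented by vectors $X,Y$ of sup norm $1$, their chordal distance is $\|x,y\|=|X\wedge Y|$. We have
$$
c_0\leq\|F(X)\|\leq 1\qquad\text{and}\qquad f^\#(x)=|\Wr(X)|/\|F(X)\|^2,
$$
where $\Wr$ is the homogenization of $F_0'F_1-F_0F_1'$, a form of degree $2d-2$ over $\OO$. Put
$$
\diam(x)=\inf\{\|x,c\| : c\in\PP(\Cv)\}.
$$
This defines an upper semicontinuous function on $\Berk$ which vanishes exactly on $\PP(\Cv)$.

\subsection{} \emph{The truncated derivative.}
Since $\chi_v<0$, we can choose $\tau\leq 1$ in $|\Cv^*|$ so small that the continuous functions $\lambda=\max(f^\#,\tau)$ and $\varphi=\log\lambda$ satisfy
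$$
\int\varphi\,d\mu=-4\gamma,\qquad\text{with }\gamma>0.
$$
Choose $r_0\in|\Cv^*|$ with $r_0<\min(|\pi|,\tau c_0^2)$. Then in every test field, we have
\begin{equation}\label{eq:contract}
\|x,z\|\leq r_0\quad\Longrightarrow\quad \|f(x),f(z)\|\leq\lambda(x)\,\|x,z\|.
\end{equation}
Indeed, we may assume $|x|\leq 1$ and $z=x+h$. Then $\|F(z,1)\|=\|F(x,1)\|$, and $F(x,1)\wedge F(z,1)$ differs from $\pm\Wr(x,1)h$ by an integral multiple of $h^2$.

Write $\varphi_n=\frac1n\sum_{i=0}^{n-1}\varphi\circ f^i$. By the chain rule, $(f^n)^\#\leq e^{n\varphi_n}$.

\begin{proposition}\label{pro:deviation}
\begin{enumerate}
\item There is a $c>0$ such that $\mu\{\varphi_n>-2\gamma\}\ll e^{-cn}$.
\item For $\mu$-almost every $\zeta$, we have $(f^n)^\#(\zeta)\to 0$ and $\diam(\zeta)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Let $\mathcal{L}=d^{-1}f_*$ be the operator which averages a continuous function on $J$ over preimages, counted with multiplicity. The only $\mathcal{L}$-invariant probability measure on $J$ is $\mu$. Therefore $\frac1m\sum_{i=1}^m\mathcal{L}^i\varphi$ tends to $-4\gamma$ uniformly on $J$. Choose $m$ for which it is at most $-3\gamma$. Let $\zeta_0,\zeta_1,\dots$ be the stationary Markov chain with transition operator $\mathcal{L}$, so that $f(\zeta_{i+1})=\zeta_i$. The sum of $\varphi(\zeta_i)$ over any $m$ consecutive indices is bounded, and its expectation given the earlier terms is at most $-3\gamma m$. By Azuma's inequality, the probability that $\sum_{i=1}^n\varphi(\zeta_i)>-2\gamma n$ decays exponentially. This sum is $n\varphi_n(\zeta_n)$, and $\zeta_n$ has law $\mu$.

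(2): By (1) and the Borel--Cantelli lemma, we have $n\varphi_n(\zeta)\to-\infty$ for almost all $\zeta\in J$. Suppose such a point lies in $\PP(\Cv)$. By (\ref{eq:contract}), it lies in an open disc all of whose forward images have diameter at most $r_0$. This disc has positive measure. So for large $n$, its image under $f^n$ contains any two given nonexceptional points. Taking them at distance $1$ gives a contradiction.
\end{proof}

\subsection{} \emph{Close pairs.}
We will say that a pair $x,y\in\PP(C)$ is \emph{close} if $\|x,y\|<\diam(x)$. For any pair, put
$$
R_n(x,y)=\sup\{\|f^n(x),f^n(z)\| : \|x,z\|\leq\|x,y\|\},
$$
where $z$ runs over points in all test fields containing $C$. This is the maximum of a continuous function along the fibers of a closed subset of $(\PP\times\PP\times\PP)^\an$. Hence $R_n$ is upper semicontinuous on $(\PP\times\PP)^\an$. Observe that $R_n(x,y)<1$ implies $\|x,y\|<1$.

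\begin{proposition}\label{pro:close}
Let $x\in\PP(C)$ have positive diameter.
\begin{enumerate}
\item If $(x,y)$ is close, then so are $(y,x)$ and $(f(x),f(y))$.
\item If $(x,y)$ is close and $(f^n)^\#(x)\to0$, then $R_n(x,y)\to 0$.
\item The number of $y$ such that $(x,y)$ is close and $f^n(y)=f^n(x)$ is at least $\diam(f^n(x))/(f^n)^\#(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $g=f^n$, $r=\diam(x)$, and $r'=\diam(g(x))$. Inverting the coordinates on the source and target if necessary, we may assume $|x|\leq1$ and $|g(x)|\leq 1$. For every nonzero $\phi\in\Cv(T)$, factoring into linear terms shows that
$$
|\phi(z)-\phi(x)|\leq|\phi(x)|\,|z-x|/r\qquad\text{when }|z-x|<r.
$$
Take $\phi=g-c$, with $c\in\Cv$ varying, and then $\phi=g'$. On this open disc, we obtain
\begin{equation}\label{eq:generic-disc}
|g(z)-g(x)|\leq r'|z-x|/r\qquad\text{and}\qquad |g'(z)|=g^\#(x).
\end{equation}
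Write $g(x+h)-g(x)=\sum_{i\geq1}b_ih^i$. The second statement gives $|ib_i|r^{i-1}\leq g^\#(x)$. Since $|i|\geq 1/i$ and $r\leq1$, we have
\begin{equation}\label{eq:coefficients}
|b_i|r^i\leq i\,g^\#(x).
\end{equation}

(1): Symmetry follows from the ultrametric inequality, and the rest from (\ref{eq:generic-disc}).

(2): Put $\kappa=\|x,y\|/r<1$. Then (\ref{eq:coefficients}) gives $R_n(x,y)\leq g^\#(x)\max_i i\kappa^i$.

(3): Let $q$ be the number in question. The zeros of $g-g(x)$ are simple because $g(x)\notin\Cv$. So the Gauss norm of $g-g(x)$ on the disc of radius $s$ about $x$ is $|b_q|s^q$ when $s$ is slightly less than $r$. If $s>r$ and $s\in|\Cv^*|$, the disc has a center in $\Cv$. The Gauss norm is then equal to $|g(z)-g(x)|$ for some $z\in\Cv$, and hence is at least $r'$. By continuity in $s$, we have $|b_q|r^q\geq r'$. Now use (\ref{eq:coefficients}).
\end{proof}

\section{Witt vectors and the period of a branch}

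\subsection{} \emph{Lifts.}
Let $C$ be a test field, and let $\OO_C^\flat$ be the inverse limit of $\OO_C/p$ under the Frobenius map. We recall the following from \cite{Fontaine}\cite{FF}. There is a functorial surjection
$$
\theta\colon W(\OO_C^\flat)\otimes_{W(\mathbb{F})}\OO\longrightarrow\OO_C .
$$
A compatible system of $p$-power roots of $s\in\OO_C$ defines an element $s^\flat\in\OO_C^\flat$, and its Teichm\"uller representative satisfies $\theta([s^\flat])=s$. The kernel of $\theta$ is generated by the non-zero-divisor $\xi=\pi-[\pi^\flat]$, where we choose $\pi^\flat$ once and for all over $\Cv$. Let $A(C)$ be the quotient of the source by $\xi^2$, and put $B(C)=A(C)[1/p]$. Thus $A(C)$ is an extension of $\OO_C$ by $\OO_C\xi$, and the $k$-algebra $B(C)$ is an extension of $C$ by $C\xi$. If $1^\flat$ is a compatible system of primitive $p$-power roots of unity, then
\begin{equation}\label{eq:2pii}
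[1^\flat]=1+\vartheta\xi\quad\text{in }A(\Cv),\qquad\text{with }\vartheta\neq0.
\end{equation}

A \emph{lift} of $x\in\PP(C)$ is a point of $\PP(B(C))$ above it. It is \emph{integral} if it comes from $\PP(A(C))$. If $|x|\leq 1$, two lifts differ by $u\xi$ for some $u\in C$, and we define their distance $|\tilde x-\tilde x'|$ to be $|u|$. If $|x|\geq1$, we use the coordinate $1/x$. The integral lifts form a closed ball of radius $1$, and $f$ multiplies the distance between two lifts of $x$ by $f^\#(x)$. A point $a\in\PP(k)$ has a constant lift, again denoted $a$.

If $\tilde x$ and $\tilde y$ are integral lifts of $x$ and $y=f(x)$, then
\begin{equation}\label{eq:defect}
|f(\tilde x)-\tilde y|\leq c_0^{-1}.
\end{equation}
Indeed, suppose that $|y|\leq1$. We have $f(\tilde x)=u_0/u_1$ with $u_i\in A(C)$ and $|\theta(u_1)|\geq c_0$, and $u_0-\tilde yu_1$ lies in $\OO_C\xi$. The case $|y|\geq 1$ is symmetric.

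\subsection{} \emph{Periods.}
Let $\bx$ be a branch in $\PP(C)$, and put
$$
E_m(\bx)=c_0^{-1}\sup_{i\geq m}\,(f^i)^\#(x_i).
$$
We say $\bx$ is \emph{contracting} if $E_m(\bx)\to0$. In that case, choose integral lifts $\tilde x_n$. By (\ref{eq:defect}), the lifts $f^n(\tilde x_n)$ of $x_0$ converge. Their limit $\wp(\bx)$ is independent of the choices, and we call it the \emph{period} of $\bx$. It satisfies
\begin{equation}\label{eq:period}
|\wp(\bx)-f^m(\tilde x_m)|\leq E_m(\bx)\qquad\text{and}\qquad \wp(\bx)=f^j\big(\wp(\bx^{(j)})\big),
\end{equation}
where $\bx^{(j)}=(x_j,x_{j+1},\dots)$. Its formation commutes with isometric automorphisms of $C$ over $\Cv$.

For example, if $f=x^p$ and $|x_0|\leq1$, then $\bx$ is a choice of $x_0^\flat$, and its period is $[x_0^\flat]$.

\subsection{} \emph{Differences of periods at finite level.}
For $x,y\in\PP(C)$ with $f^m(x)=f^m(y)$, choose integral lifts and put
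$$
\Delta_m(x,y)=\max\big\{|f^m(\tilde x)-f^m(\tilde y)|,\ (f^m)^\#(x),\ (f^m)^\#(y)\big\}.
$$
This is independent of the lifts and is unchanged by enlarging $C$. So it is a function on the Berkovich space of the curve $f^m(x)=f^m(y)$. We have
\begin{equation}\label{eq:delay}
\Delta_{m+j}(x,y)=(f^j)^\#(f^m(x))\cdot\Delta_m(x,y).
\end{equation}
If $\bx$ and $\by$ are contracting branches over the same point, (\ref{eq:period}) gives
\begin{equation}\label{eq:compare}
\big|\,\Delta_m(x_m,y_m)-|\wp(\bx)-\wp(\by)|\,\big|\leq\max\{E_m(\bx),E_m(\by)\}.
\end{equation}

\begin{lemma}\label{lem:continuous}
The function $\Delta_m$ is continuous.
\end{lemma}

\begin{proof}
Let $\tilde X,\tilde Y\in A(C)^2$ lift vectors $X,Y$ of norm $1$ representing $x,y$, and write $F^m(\tilde X)\wedge F^m(\tilde Y)=u\xi$. Then
$$
|f^m(\tilde x)-f^m(\tilde y)|=|u|\big/\big(\|F^m(X)\|\,\|F^m(Y)\|\big).
$$
Now let $\eta_i\to\eta$ be a convergent sequence in the Berkovich space, and choose such data $\tilde X_i,\tilde Y_i,u_i$ for $\eta_i$ over test fields $C_i$. Given a nonprincipal ultrafilter, let $C$ be the ring of bounded sequences in $\prod C_i$ modulo the sequences tending to zero along it. This is a test field, and the classes of $(X_i)$ and $(Y_i)$ represent $\eta$. The functors $R\mapsto R^\flat$ and $W$ commute with products. So the ring map $\prod\OO_{C_i}\to\OO_C$ induces an $\OO$-algebra map $\prod A(C_i)\to A(C)$ which commutes with $\theta$ and sends $\xi$ to $\xi$. The images of $(\tilde X_i)$ and $(\tilde Y_i)$ can therefore be used to compute $\Delta_m(\eta)$, and for them we have $|u|=\lim|u_i|$. Thus $\Delta_m(\eta)=\lim\Delta_m(\eta_i)$ along every nonprincipal ultrafilter.
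\end{proof}

\begin{lemma}\label{lem:ax}
Let $\zeta\in\Berk$ be a point of type II, let $\HH$ be its completed residue field, let $t\in\PP(\HH)$ be the tautological point, and let $C$ be the completion of $\bar\HH$. For every lift $\tilde t\in\PP(B(C))$ of $t$, there is a $\sigma\in\Gal(\bar\HH/\HH)$ such that
$$
|\sigma\tilde t-\tilde t|\geq c_1\diam(\zeta),\qquad\text{where }c_1=|\vartheta|/5.
$$
\end{lemma}

\begin{proof}
We may assume $|t|\leq1$. Write $t=b+es$, where $b,e\in\OO_{\Cv}$, $|e|=\diam(\zeta)$, and $s$ is a unit whose reduction generates the residue field of $\HH$ over that of $\Cv$. Choose $s^\flat$ and lifts $\tilde b,\tilde e\in A(\Cv)$. Then we can write
$$
\tilde t=\tilde b+\tilde e[s^\flat]+es\vartheta u\xi,\qquad\text{with }u\in C.
$$
If $\sigma s^\flat=(1^\flat)^j s^\flat$ with $j\in\{0,1\}$, then (\ref{eq:2pii}) gives $\sigma\tilde t-\tilde t=es\vartheta(j+\sigma u-u)\xi$. So if the lemma fails, we have $|j+\sigma u-u|<1/5$ for all such $\sigma$. After a small perturbation, we may assume that $u\in\bar\HH$.

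Let $\HH_\infty=\HH(s^{1/p^\infty})$. Ax's theorem \cite{Ax} states that an algebraic element whose conjugates over $\HH_\infty$ all lie within $\epsilon$ of it lies within $p^{p/(p-1)^2}\epsilon\leq4\epsilon$ of $\HH_\infty$. The case $j=0$ therefore gives an element $u'$ of some $\HH(s^{1/p^n})$ with $|u-u'|<1$. The elements $s^{i/p^n}$, for $0\leq i<p^n$, form an orthonormal basis of this field over $\HH$, because their reductions are linearly independent. In particular, there is a $\sigma$ with $j=1$. In this basis, $1+\sigma u'-u'$ has constant coefficient $1$. So $|1+\sigma u'-u'|\geq1$, and hence $|1+\sigma u-u|\geq 1$. This is a contradiction.
\end{proof}

\section{The local criterion}\label{sec:local}

The result of this section takes the place of Eisenstein's criterion. It makes no assumption on the reduction of $f$.

\begin{thm}\label{thm:local}
Let $x_0=a\in\PP(k)$, and let $x_1,\dots,x_n\in\PP(\bar k)$ satisfy $f(x_j)=x_{j-1}$. Put
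$$
\Lambda=\max_{0\leq j\leq i\leq n}\lambda(x_{j+1})\cdots\lambda(x_i)\geq1 .
$$
Let $0<w\leq1$, and suppose that $|f^n(\tilde x_n)-a|\geq w$ for every integral lift $\tilde x_n$ of $x_n$ over $\Cv$. Then every $y\in f^{-n}(a)$ satisfying
$$
R_n(x_n,y)<(wr_0c_0/\Lambda)^2
$$
is conjugate to $x_n$ over $k$.
\end{thm}

\subsection{} \emph{Discs around a generator.}\label{subsec:discs}
Let $L$ be a finite extension of $k$. Write $\OO_L=\OO[\beta]$, and let $P\in\OO[T]$ be the minimal polynomial of $\beta$. For $\rho\in|\Cv^*|$ with $\rho<|\pi|$, let $D_\rho\subset\OO_{\Cv}$ be the largest disc about $\beta$ on which $|P|\leq\rho$. Then $P$ maps $D_\rho$ onto the closed disc of radius $\rho$ about $0$. For $T\in D_\rho$, we have
\begin{align}
\max(|c(T)|,\rho)&=\max(|c(\beta)|,\rho)&&\text{for all }c\in\OO[T],\label{eq:values1}\\
|c(T)|&=|c(\beta)|&&\text{for all $c\in k[T]$ with }\deg c<\deg P.\label{eq:values2}
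\end{align}
Indeed, $c(\beta)\mapsto c(T)$ is a well-defined $\OO$-algebra map from $\OO_L$ to the quotient of $\OO_{\Cv}$ by the elements of absolute value at most $\rho$. It sends units to units. A power of a uniformizer of $L$ is a unit times $\pi$, and $\rho<|\pi|$, so it also preserves the absolute value of a uniformizer. This proves (\ref{eq:values1}). For (\ref{eq:values2}), scale $c$ to be primitive. Then $c(\beta)\notin\pi\OO_L$, and so $|c(\beta)|>\rho$ and (\ref{eq:values1}) applies.

\subsection{} \emph{Proof of theorem \ref{thm:local}.}
After conjugating by an element of $\mathrm{PGL}_2(\OO)$, we may assume $a=0$. We use the notation of \ref{subsec:discs} with $L=k(x_n)$, and we put $\rho_0=r_0c_0/\Lambda$. For each $j$, choose a vector $X_j\in\OO[T]^2$ with one coordinate equal to $1$ such that $X_j(\beta)$ represents $x_j$. For $j=0$ take the constant vector. Let $z_j(T)\in\PP$ be the point represented by $X_j(T)$.

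Let us first show that the rational function $\phi=f^n\circ z_n\in k(T)$ satisfies $|\phi|\leq r_0$ on $D_{\rho_0}$. Fix $T\in D_{\rho_0}$. Applying (\ref{eq:values1}) to the coordinates of $F(X_j)$ and to $\Wr(X_j)$, and using $\rho_0<\tau c_0^2$, we find $\lambda(z_j(T))=\lambda(x_j)$. The polynomial $F(X_j)\wedge X_{j-1}$ vanishes at $\beta$, and so
$$
\|f(z_j(T)),z_{j-1}(T)\|\leq\rho_0/c_0=r_0/\Lambda .
$$
By (\ref{eq:contract}) and descending induction on $j$, we then have
$$
\|f^{n-j}(z_n(T)),z_j(T)\|\leq\frac{r_0}{\Lambda}\max_{j\leq i\leq n}\lambda(x_{j+1})\cdots\lambda(x_i)\leq r_0 .
$$
The case $j=0$ is the bound we wanted.

Since $\phi(\beta)=0$, we can write $\phi=PN/Q$ in lowest terms, with $N,Q\in k[T]$. As $Q$ has no zero on $D_{\rho_0}$, its absolute value there is a constant $q$. Choose a lift $\tilde\beta\in A(\Cv)$ of $\beta$. Then $z_n(\tilde\beta)$ is an integral lift of $x_n$, and $P(\tilde\beta)$ lies in $\OO_{\Cv}\xi$. Our hypothesis therefore implies
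$$
|N(\beta)|\geq wq .
$$

Now expand $N=\sum_i a_iP^i$ with $\deg a_i<\deg P$. By (\ref{eq:values2}), each $|a_i|$ is constant on $D_{\rho_0}$. For all but finitely many values of $|P(T)|$, the nonzero terms of the sum have distinct absolute values. Letting $|P(T)|$ tend to $\rho_0$ and using $|\phi|\leq 1$, we obtain $|a_i(\beta)|\rho_0^{i+1}\leq q$ for all $i$. So if $\rho<w\rho_0^2$ and $i\geq1$, then
$$
|a_i(\beta)|\rho^i\leq q\rho/\rho_0^2<wq\leq|a_0(\beta)| .
$$
Thus $|N|\geq wq$ throughout $D_\rho$. It follows that the zeros of $\phi$ in $D_\rho$ are roots of $P$, and that $|\phi|\geq w\rho$ at some point of $D_\rho$.

By assumption, we can choose $\rho<w\rho_0^2$ with $w\rho>R_n(x_n,y)$. The sets $z_n(D_\rho)$ and $\{z:\|x_n,z\|\leq\|x_n,y\|\}$ are discs about $x_n$ in the same affine coordinate, and so one contains the other. By our choice of $\rho$, the first is not contained in the second. Therefore $y=z_n(T)$ for some $T\in D_\rho$. Since $\phi(T)=f^n(y)=0$, the point $T$ is conjugate to $\beta$ over $k$. Since $z_n$ is defined over $k$, the point $y$ is conjugate to $x_n$.
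\qed

\part{Sibling curves and Galois orbits}

\section{Sibling curves}

From here through section~\ref{sec:global}, we also assume that $f$ is not special.

\subsection{} \emph{Sibling curves.}
A \emph{sibling curve} is an irreducible component $\Gamma$ over $\Kb$ of one of the curves $f^m(x)=f^m(y)$ in $\PP\times\PP$. Its image $f\Gamma$ under $f\times f$, its transpose, and its Galois conjugates are again sibling curves. The \emph{depth} of $\Gamma$ is the least $m$ such that $f^m\Gamma$ is the diagonal. There are finitely many sibling curves of each depth.

\begin{proposition}\label{pro:generate}
There is an integer $m_0\geq0$ with the following property. Let $\Gamma$ be a sibling curve of depth $m\geq m_0$. Then over any algebraically closed extension of $\Kb$, the equivalence relation on $\PP$ generated by $\Gamma,f\Gamma,\dots,f^m\Gamma$ contains all pairs $(x,y)$ with $f^{m-m_0}(x)=f^{m-m_0}(y)$.
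\end{proposition}

\begin{proof}
We use Pakovich's theorem \cite[thm.\ 1.1]{Pakovich}. It states that, as $f$ is not special, there are finitely many complex rational functions $g_1,\dots,g_l$ such that every nonconstant $g$ satisfying $g\circ f=f_1\circ g$ for some rational function $f_1$ has the form $u\circ g_j\circ f^s$, where $s\geq0$ and $u$ is a M\"obius transformation. Choose $m_0$ such that every $g_j$ which is a right compositional factor of an iterate of $f$ is a right factor of $f^{m_0}$.

Let $L$ be the field of rational functions $\phi$ over $\Kb$ satisfying $\phi(x)=\phi(y)$ on every curve $f^i\Gamma$. It contains $f^m$ and is stable under $\phi\mapsto\phi\circ f$. By L\"uroth's theorem, we have $L=\Kb(g)$ for some $g$, and $g\circ f=f_1\circ g$ for some $f_1$. Hence $g=u\circ g_j\circ f^s$. Since $f^m\in L$, the function $g_j$ is a right factor of $f^{m-s}$, and therefore of $f^{m_0}$. So $f^{m_0+s}$ is a function of $g$, and $\Gamma$ has depth at most $m_0+s$. Thus $s\geq m-m_0$.

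It remains to show that $g(x)=g(y)$ implies that $x$ and $y$ are equivalent. Suppose first that $x$ is transcendental over $\Kb$. Its equivalence class is finite and stable under automorphisms over $\Kb(x)$. The monic polynomial with this set of roots has coefficients in $\Kb(x)$, and they are unchanged when $x$ is replaced by an equivalent point. So they lie in $\Kb(g(x))$. The class therefore contains all conjugates of $x$ over $\Kb(g(x))$, as desired. The general case follows because every composite of the correspondences $f^i\Gamma$ and their transposes is Zariski closed.
\end{proof}

\subsection{} \emph{Generic branches.}\label{subsec:generic}
Let $t$ be an indeterminate, and let $\mathcal{B}$ be the profinite set of branches $\omega=(\omega_0,\omega_1,\dots)$ over $t$ in an algebraic closure of $\Kb(t)$. Let $Y_n$ be the smooth projective curve whose function field is the splitting field of $f^n(x)-t$ over $\Kb(t)$. Let $G$ be the Galois group of the union of these fields over $\Kb(t)$. It acts transitively on $\mathcal{B}$.

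It also acts on the compact space $\mathsf{Y}=\lim_n Y_n^\an$, with quotient $\Berk$. Let $\nu$ be the unique $G$-invariant probability measure on $\mathsf{Y}$ above $\mu$. Each $\omega_n$ defines a map $\mathsf{Y}\to\Berk$, and averaging over $G$ shows that it sends $\nu$ to $d^{-n}(f^n)^*\mu=\mu$.

Suppose $\eta\in\mathsf{Y}$ lies above a point $\zeta$ of positive diameter, as almost all do, and let $\HH$ be the completed residue field of $\zeta$. Then $\eta$ is given by an embedding of all our splitting fields in $\bar\HH$. So each $\omega\in\mathcal{B}$ gives a branch $\omega(\eta)$ in the completion of $\bar\HH$. For any fixed $\omega$, this branch is contracting for almost all $\eta$, by part (1) of proposition~\ref{pro:deviation} and the Borel--Cantelli lemma.

Every sibling curve $\Gamma$ has a generic point of the form $(\omega_n,\omega'_n)$. Let $\mu_\Gamma$ be the image of $\nu$ under the resulting map $\mathsf{Y}\to\Gamma^\an$. Both its projections are $\mu$.

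\begin{proposition}\label{pro:equidistribution}
The measure $\mu_\Gamma$ depends only on $\Gamma$. Let $P_1,P_2,\dots$ be distinct points of $\Gamma(\Kb)$ whose first coordinates have canonical heights tending to $0$, and let $U\subseteq G_K$ be open and closed. Then the images of the Haar measure on $U$ under $\sigma\mapsto\sigma P_j$ converge weakly to $\int_U\mu_{\sigma\Gamma}\,d\sigma$.
\end{proposition}

\begin{proof}
Pull the canonically metrized line bundle $\OO(1)$ of $f$ back along $t\colon Y_n\to\PP$. The result is ample and semipositive, and $Y_n$ has height zero for it. Its curvature measure at $v$, normalized to have mass $1$, is $G$-invariant and lies above $\mu$. So it is the image of $\nu$. By the theorem of Chambert-Loir and Yuan \cite{CL}\cite[thm.\ 3.1]{Yuan}, the Galois orbits of any sequence of distinct points of $Y_n$ with heights tending to zero, over any number field of definition, equidistribute to this measure.

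Apply this to lifts of the $P_j$. We see that for all sufficiently small open subgroups $U'$, the orbits $U'P_j$ equidistribute to $\mu_\Gamma$. Such sequences $P_j$ exist, for instance with preperiodic coordinates, and so $\mu_\Gamma$ is independent of the choices. For general $U$, write $U$ as a disjoint union of cosets $U'\sigma$ and apply this to each of the sequences $\sigma P_j$.
\end{proof}

\subsection{} \emph{Wild curves.}
We will say a sibling curve $\Gamma$ is \emph{wild} if the Borel set $N_\Gamma\subseteq\Gamma^\an$ of close pairs satisfies $\mu_\Gamma(N_\Gamma)>0$. The map $f\times f$ sends $\mu_\Gamma$ to $\mu_{f\Gamma}$. So by part (1) of proposition~\ref{pro:close}, if $\Gamma$ is wild, then so are $f\Gamma$ and the transpose of $\Gamma$.

\begin{proposition}\label{pro:wild}
There are wild curves of arbitrarily large depth.
\end{proposition}

\begin{proof}
For almost every $\zeta$, we have $(f^n)^\#(\zeta)\to0$ and $\limsup_n\diam(f^n(\zeta))>0$, by proposition~\ref{pro:deviation} and Poincar\'e recurrence. Let $x$ represent such a point. By part (3) of proposition~\ref{pro:close}, there are infinitely many close pairs $(x,y)$ lying on sibling curves. These curves must have unbounded depth.

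So for any $m$, the first projections of the countably many sets $N_\Gamma$, with $\Gamma$ of depth at least $m$, cover almost all of $\Berk$. It is then enough to show that the projection of a $\mu_\Gamma$-null set $N$ is $\mu$-null. Let $(\omega_n,\omega_n')$ be a generic point of $\Gamma$. The map $\omega_n\colon Y_n\to\PP$ is a Galois cover. So the preimage in $Y_n^\an$ of the projection of $N$ is a finite union of $G$-translates of the preimage of $N$. These are null because $\nu$ is $G$-invariant.
\end{proof}

\section{Separation by periods}

Our goal here is the following statement, which is false for $x^6$ at $2$.

\begin{thm}\label{thm:separation}
There are $\epsilon_0>0$ and $m_1\geq 1$ such that every sibling curve $\Gamma$ of depth $m\geq m_1$ satisfies
$$
\int\min(1,\Delta_m)\,d\mu_\Gamma\geq\epsilon_0 .
$$
\end{thm}

\subsection{} \emph{The period pseudometric.}
For $\omega,\omega'\in\mathcal{B}$, define
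\begin{align*}
\delta(\omega,\omega')&=\int\min\big(1,|\wp(\omega(\eta))-\wp(\omega'(\eta))|\big)\,d\nu(\eta),\\
\delta_m(\omega,\omega')&=\int\min\big(1,\Delta_m(\omega_m,\omega'_m)\big)\,d\nu .
\end{align*}
The first integrand is almost everywhere the limit of the second, by (\ref{eq:compare}). Further, $|\delta-\delta_m|$ is at most $2\int\min(1,E_m(\omega(\eta)))\,d\nu$. This bound is independent of $\omega$, since $G$ is transitive, and it tends to $0$. So $\delta$ is the uniform limit of the locally constant functions $\delta_m$. It is therefore a continuous, $G$-invariant pseudometric on $\mathcal{B}$.

\begin{lemma}\label{lem:nonzero}
The pseudometric $\delta$ is not identically zero.
\end{lemma}

\begin{proof}
Suppose it is, and fix $\omega$. By Fubini's theorem, there is a point $\eta$ above some $\zeta$ of diameter $r>0$ such that $\bx=\omega(\eta)$ is contracting and such that, for almost every $g\in G$, the branch $(g\omega)(\eta)$ is contracting with period $\wp(\bx)$. Let $\HH$ be as in \ref{subsec:generic}. Any $\sigma\in\Gal(\bar\HH/\HH)$ restricts to an element $\bar\sigma\in G$. Choosing $g$ such that both $g$ and $\bar\sigma g$ have the property above, we see that $\sigma\wp(\bx)=\wp(\bx)$.

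Choose $m$ with $E_m(\bx)<c_1r$. The branch $\sigma\bx$ has the same period and the same value of $E_m$ as $\bx$, and so $\Delta_m(x_m,\sigma x_m)<c_1r$ by (\ref{eq:compare}). Let $\eta_m$ be the image of $\eta$ in $Y_m^\an$, and let $H$ be its stabilizer in the Galois group of $Y_m$ over $\PP$. Every element of $H$ is the restriction of some $\sigma$. Hence at the point $\eta_m$, we have
\begin{equation}\label{eq:almost-invariant}
\Delta_m(\omega_m,h\omega_m)<c_1r\qquad\text{for all }h\in H .
\end{equation}

By lemma~\ref{lem:continuous}, this holds on a neighborhood of $\eta_m$. Shrinking the neighborhood, we may assume that the stabilizers of all its points are contained in $H$. Its image in $\Berk$ is a neighborhood of $\zeta$, and so it contains a point $\zeta'$ of type II with diameter at least $r$. Take a point of the neighborhood above $\zeta'$, choose an integral lift of the value of $\omega_m$ there, and apply $f^m$. We obtain a lift of the tautological point of $\zeta'$. By (\ref{eq:almost-invariant}), every Galois automorphism moves it by less than $c_1r$. This contradicts lemma~\ref{lem:ax}.
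\end{proof}

\begin{lemma}\label{lem:all-or-nothing}
If $\delta(\omega,\omega')=0$ for some pair with $\omega_1\neq\omega'_1$, then $\delta$ is identically zero.
\end{lemma}

\begin{proof}
Define the \emph{type} of a pair $(\omega,\omega')$ to be the sequence of sibling curves $\Gamma_m$ with generic points $(\omega_m,\omega_m')$. Then $\Gamma_0$ is the diagonal, and $f\Gamma_{m+1}=\Gamma_m$. Conversely, every sequence of sibling curves with these two properties is a type. In fact, since the maps $\Gamma_{i+1}\to\Gamma_i$ are surjective, every point of $\Gamma_m$ with coordinates in $f^{-m}(t)$ extends to a pair of that type.

The vanishing of $\delta(\omega,\omega')$ means that the law of $\Delta_m$ under $\mu_{\Gamma_m}$ tends to the point mass at $0$. This depends only on the type, which we then call \emph{null}. Define the $j$-th \emph{delay} of a type by inserting $j$ more copies of the diagonal at the beginning. On $\Gamma_m$, the factor $(f^j)^\#(f^m(x))$ in (\ref{eq:delay}) has the same law as $(f^j)^\#$ has under $\mu$. This law is independent of $m$, is bounded, and has no mass at $0$. Hence a type is null if and only if its $j$-th delay is.

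Now let $(\Gamma_m)$ be a null type for which $\Gamma_1$ is not the diagonal. Then $\Gamma_m$ has depth $m$. Fix any $\omega\in\mathcal{B}$, let $G_m\subseteq G$ be the stabilizer of $\omega_m$, and put
$$
H=\{g\in G:\delta(g\omega,\omega)=0\}.
$$
This is a closed subgroup containing $\bigcap_mG_m$. We will show that it contains $G_{m_0}$, where $m_0$ is as in proposition~\ref{pro:generate}. It is enough to show that every open subgroup $U\supseteq H$ does.

By compactness, we have $G_m\subseteq U$ for some $m\geq m_0$. So there is a well-defined map
$$
f^{-m}(t)\longrightarrow G/U,\qquad g\omega_m\longmapsto gU .
$$
Suppose two elements of $f^{-m}(t)$ form a point of $\Gamma_i$, where $i\leq m$. This point extends to a pair $(g\omega,g'\omega)$ whose type is the $(m-i)$-th delay of our null type. Then $g^{-1}g'\in H$, and so the two elements have the same image in $G/U$. By proposition~\ref{pro:generate}, our map is therefore constant on the fibers of $f^{m-m_0}$. In other words, we have $G_{m_0}\subseteq U$.

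Thus $\delta(\omega,\omega')=0$ whenever $\omega_{m_0}=\omega'_{m_0}$. So the $m_0$-th delay of every type is null, and hence every type is null.
\end{proof}

\subsection{} \emph{Proof of theorem \ref{thm:separation}.}
By the two lemmas, $\delta$ is positive on the compact set of pairs with $\omega_1\neq\omega_1'$. Let $2\epsilon_0$ be its minimum there, and choose $m_1$ such that $|\delta-\delta_m|\leq\epsilon_0$ for $m\geq m_1$. A sibling curve of depth $m\geq m_1$ has a generic point $(\omega_m,\omega'_m)$ with $\omega_1\neq\omega_1'$, and the integral in question is $\delta_m(\omega,\omega')$.
\qed

\section{The conjugates of a branch}\label{sec:global}

We now prove theorem~\ref{thm:main}. Let $\bx$ be a branch over a nonperiodic point $a\in\PP(K)$. We must show that its $G_K$-orbit is open.

\subsection{} \emph{Random conjugates.}
The points $x_n$ are distinct, and $\hh(x_n)=d^{-n}\hh(a)$. An orbit with nonempty interior is open. So we may discard finitely many terms of $\bx$ and enlarge $K$ to contain the new initial term, which does not affect the hypothesis on $\chi_v$. We can therefore assume from the start that no $x_n$ is $\infty$ or a critical point of $f$.

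Let $Z_n=G_Kx_n$. We view $G_K$ as a probability space, with Haar measure $\Pr$ and expectation $\mathbb{E}$, and we consider the random variables
$$
S_n(\sigma)=\sum_{i=1}^n\varphi(\sigma x_i).
$$
The sequence $\sigma x_i$ is not stationary, and to control these sums we need two quantitative facts.

The first is Baker's theorem \cite[thm.\ 1.14]{Baker}. It gives a constant $c'>0$ such that a number field of degree $D\geq2$ containing $K$ has $O(D\log D)$ points of canonical height at most $c'/D$. The field $K(x_n)$ contains $x_0,\dots,x_n$, and so $n\ll|Z_n|\log(2|Z_n|)$. In particular,
\begin{equation}\label{eq:baker}
|Z_n|\gg n^{1/2}.
\end{equation}

The second is the theorem of Favre and Rivera-Letelier \cite[thms.\ 7, 8]{FRL1}. Let $\psi$ be a continuous function on $\Berk$ which is piecewise affine on a finite tree in $\Berk\setminus\PP(\Cv)$ and locally constant off it. Then
\begin{equation}\label{eq:frl}
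\Big|\mathbb{E}\,\psi(\sigma x_n)-\int\psi\,d\mu\Big|\ll
\Big(\hh(x_n)+\frac{\log(2|Z_n|)}{|Z_n|}\Big)^{1/2}\max\big\{\mathrm{Lip}(\psi),\langle\psi,\psi\rangle^{1/2}\big\}.
\end{equation}
Here $\mathrm{Lip}(\psi)$ is the chordal Lipschitz constant, $\langle\psi,\psi\rangle$ is the Dirichlet energy, and the implied constant is independent of $\psi$ and $n$.

\begin{proposition}\label{pro:sums}
\begin{enumerate}
\item The variables $\frac1n\max_{0\leq j\leq i\leq n}(S_i-S_j)$ tend to $0$ in probability.
\item There is a $c>0$ such that the following holds for all $j\geq 0$ and $m\geq1$. Outside an event of probability $O(m^{-c})$, uniformly in $j$, we have
$$
S_{j+i}-S_j\leq-\gamma i\ \text{ for all }i\geq m,\qquad S_j-S_{j-i}\leq-\gamma i\ \text{ for }m\leq i\leq j.
$$
\end{enumerate}
In particular, $\sigma\bx$ is almost surely contracting.
\end{proposition}

\begin{proof}
Put $\psi_s=\max(\varphi_s+2\gamma,0)$. The formula for $f^\#$ shows that $\varphi$, and hence $\psi_s$, is a function to which (\ref{eq:frl}) applies. The map $f$ is Lipschitz, and composition with it multiplies Dirichlet energies by $d$. So the last factor in (\ref{eq:frl}) is $O(b^s)$ for some constant $b>1$. By (\ref{eq:baker}) and proposition~\ref{pro:deviation}, there is then a $c_2>0$ such that
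$$
\mathbb{E}\,\psi_s(\sigma x_n)\ll e^{-c_2s}+b^sn^{-1/5}.
$$

For an interval $I$ of $\ell$ positive integers, let $M(I)$ be the maximum of the sums $\sum_{n\in I'}(\varphi(\sigma x_n)+2\gamma)$ over all subintervals $I'\subseteq I$, including the empty one. Replacing $\varphi$ by $\varphi_s$ changes each of these sums by $O(s)$. Hence $M(I)\leq\sum_{n\in I}\psi_s(\sigma x_n)+O(s)$, and
$$
\mathbb{E}\,M(I)\ll\ell e^{-c_2s}+b^s\ell^{4/5}+s .
$$
Taking $s$ to be about $(\log\ell)/(10\log b)$, we obtain $\mathbb{E}\,M(I)\ll\ell^{1-c}$ for some $c>0$, uniformly in $I$.

Part (1) follows on taking $I=[1,n]$. If one of the inequalities in (2) fails for some $i$ with $2^u\leq i<2^{u+1}$, then $M(I_u)\geq\gamma2^u$, where $I_u$ consists of the positive integers within $2^{u+1}$ of $j$. By Markov's inequality, this has probability $O(2^{-cu})$. Now sum over all $u$ with $2^{u+1}>m$.
\end{proof}

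\begin{proposition}\label{pro:nonvanishing}
Almost surely, we have $\wp(\sigma\bx)\neq a$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of $\sigma$ for which $\sigma\bx$ is contracting with period $a$, and suppose $\Pr(\Sigma)>0$. This set is measurable with respect to the sequence of variables $\sigma x_n$. By martingale convergence, there are an $n_0$ and a coset $U=\sigma_0\Gal(\Kb/K(x_{n_0}))$ such that
$$
\Pr(U\setminus\Sigma)<\epsilon_0\Pr(U)/8,
$$
where $\epsilon_0$ is as in theorem~\ref{thm:separation}. Next, observe that $E_m(\sigma\bx^{(j)})\leq c_0^{-1}\sup_{i\geq m}e^{S_{j+i}-S_j}$. So by proposition~\ref{pro:sums}, we can fix $m\geq m_1$ such that for all $j$,
$$
\Pr\big(E_m(\sigma\bx^{(j)})>\epsilon_0/4\big)<\epsilon_0\Pr(U)/8 .
$$

By (\ref{eq:baker}), for infinitely many $j\geq n_0$ there is a $\sigma_j\in G_K$ which fixes $x_j$ and moves $x_{j+1}$. The point $P_j=(x_{j+m},\sigma_jx_{j+m})$ then lies on a sibling curve of depth exactly $m$. Passing to a subsequence, we may assume this is always the same curve $\Gamma$.

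We have $U\sigma_j=U$. So for all $\sigma\in U$ outside a set of measure at most $\epsilon_0\Pr(U)/2$, both $\sigma$ and $\sigma\sigma_j$ lie in $\Sigma$, and both $\sigma\bx^{(j)}$ and $\sigma\sigma_j\bx^{(j)}$ have $E_m\leq\epsilon_0/4$. These two branches lie over the same point $\sigma x_j$, and $f^j$ sends both of their periods to $a$. Since $(f^j)^\#(\sigma x_j)\neq0$, their periods agree. By (\ref{eq:compare}), we have $\Delta_m(\sigma P_j)\leq\epsilon_0/4$. Therefore
$$
\int_U\min(1,\Delta_m(\sigma P_j))\,d\sigma\leq\tfrac34\epsilon_0\Pr(U).
$$
But by lemma~\ref{lem:continuous} and proposition~\ref{pro:equidistribution}, the left side tends to
$$
\int_U\int\min(1,\Delta_m)\,d\mu_{\sigma\Gamma}\,d\sigma,
$$
and this is at least $\epsilon_0\Pr(U)$ by theorem~\ref{thm:separation}.
\end{proof}

\begin{proposition}\label{pro:saturation}
Let $\Gamma$ be a wild curve. Then for all sufficiently large $n$, if $(x,y)\in\Gamma(\Kb)$ and $x\in Z_n$, then $y\in Z_n$.
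\end{proposition}

\begin{proof}
Suppose that for infinitely many $n$ there is a point $P_n=(\sigma_nx_n,y_n)$ of $\Gamma$ with $\sigma_n\in G_K$ and $y_n\notin Z_n$. Once $n$ exceeds the depth of $\Gamma$, we have $f^n(y_n)=a$. Let $U\subseteq G_K$ be the stabilizer of $\Gamma$, and put $\epsilon=\Pr(U)\mu_\Gamma(N_\Gamma)/6>0$.

By part (2) of proposition~\ref{pro:sums} and the boundedness of $\varphi$, there is an $M\geq0$ such that for each $l$, we have
\begin{equation}\label{eq:pliss}
S_l-S_{l-i}\leq M-\gamma i\qquad\text{for }0\leq i\leq l
\end{equation}
with probability at least $1-\epsilon$. By propositions \ref{pro:deviation} and \ref{pro:close}, we have $R_j\to0$ almost everywhere on $N_\Gamma$. So we can fix $j$ such that the open set $\{R_j<r_0e^{-M}\}$ has $\mu_\Gamma$-measure greater than $\mu_\Gamma(N_\Gamma)/2$. By proposition~\ref{pro:equidistribution}, for all large $n$ in our sequence, we have
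$$
R_j(\sigma P_n)<r_0e^{-M}
$$
with probability at least $3\epsilon$. With probability at least $2\epsilon$, the branch $\sigma\sigma_n\bx$ also satisfies (\ref{eq:pliss}) for $l=n-j$. In that event, applying (\ref{eq:contract}) $n-j$ times gives
\begin{equation}\label{eq:small}
R_n(\sigma P_n)\leq r_0e^{-\gamma(n-j)}.
\end{equation}

Now consider theorem~\ref{thm:local} for the first $n+1$ terms of $\sigma\sigma_n\bx$, a random branch with the same law as $\sigma\bx$. By proposition~\ref{pro:nonvanishing} and (\ref{eq:period}), its hypothesis holds with $w=e^{-\gamma n/8}$ with probability tending to $1$. By part (1) of proposition~\ref{pro:sums}, we also have $\Lambda\leq e^{\gamma n/8}$ with probability tending to $1$. So for large $n$, there is a $\sigma$ satisfying both of these conditions as well as (\ref{eq:small}). For this $\sigma$, we have $R_n(\sigma P_n)<(wr_0c_0/\Lambda)^2$. Thus $\sigma y_n$ is conjugate to $\sigma\sigma_nx_n$ over $k$, and hence over $K$. This contradicts $y_n\notin Z_n$.
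\end{proof}

\subsection{} \emph{Proof of theorem \ref{thm:main}.}
By proposition~\ref{pro:wild}, there is a wild curve $\Gamma$ of depth $m>m_0$. The curves $f^i\Gamma$ and their transposes are wild, and there are finitely many of them. So by proposition~\ref{pro:saturation}, for all large $n$ the set $Z_n$ is a union of classes for the equivalence relation they generate. By proposition~\ref{pro:generate}, it is then a union of fibers of $f$. In other words, we have $Z_n=f^{-1}(Z_{n-1})$ for all large $n$. The orbit of $\bx$ is the inverse limit of the sets $Z_n$, and so it is open.
\qed

\section{Postcritically finite maps and integral points}\label{sec:pcf}

We drop the standing assumptions on $f$. For each place $v$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. The following identity is well known.

\begin{proposition}\label{pro:product}
We have $\sum_vn_v\chi_v=\sum_c\hh(c)$, where $c$ runs over the critical points of $f$ with multiplicity. If this sum is less than $\frac12\log d$, then $\chi_v<0$ for some finite place $v$.
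\end{proposition}

\begin{proof}
The dynamical Mahler formula \cite{PST}\cite{FRL1} states that for $\phi\in K(x)^*$,
$$
\sum_vn_v\int\log|\phi|_v\,d\mu_v=\sum_{z\in\PP(\Kb)}\ord_z(\phi)\,\hh(z).
$$
Take $\phi=f'$. Its divisor is the ramification divisor plus $2(\infty)-2f^*(\infty)$, and the last two terms cancel on the right side. Also $\log f^\#-\log|f'|_v$ has the form $u-u\circ f$ for an integrable function $u$, and so its integral vanishes. This proves the identity. At an infinite place, $\mu_v$ has entropy $\log d$, and so $\chi_v\geq\frac12\log d$ by Ruelle's inequality \cite{Lyubich}\cite{Ruelle}. The second statement follows.
\end{proof}

\subsection{} \emph{Special maps.}\label{subsec:special}
Suppose $f$ is special. After enlarging $K$, there are a group $\mathbb{G}$, either $\mathbb{G}_{\mathrm m}$ or an elliptic curve, an isogeny $\alpha\colon\mathbb{G}\to\mathbb{G}$ of degree $d$, and a finite map $u$ from $\mathbb{G}$ onto the complement of the exceptional points in $\PP$, such that $f\circ u=u\circ\alpha$. (See \cite{Milnor}. We take a fixed point of the affine map there as the origin.)

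Suppose $a$ is not preperiodic. Then the points $P\in u^{-1}(a)$, which we may assume are rational, have infinite order. By Kummer theory \cite[thm.\ 1]{Bertrand}, the Kummer map of $P$ from $\Gal(\Kb/K(\mathbb{G}_{\mathrm{tors}}))$ to the adelic Tate module of $\mathbb{G}$ has open image. Since $\alpha^n$ divides $[d^n]$, this Galois group acts on $\alpha^{-n}(P)$ by translation by a subgroup of $\ker(\alpha^n)$ whose index is bounded independently of $n$. Hence $[K(x):K]\gg d^n$ for all $x\in f^{-n}(a)$, and $(f,a)$ is eventually stable.

\subsection{} \emph{Proof of theorem \ref{thm:pcf}.}
If $f$ is special, use \ref{subsec:special}. If not, observe that the critical points have canonical height $0$, and combine proposition~\ref{pro:product} with theorem~\ref{thm:main}.
\qed

\subsection{} \emph{Proof of corollary \ref{cor:sookdeo}.}
(1): Sookdeo \cite[thms.\ 2.5, 2.6]{Sookdeo} proved that the conclusion holds whenever $(f,a)$ is eventually stable. (See also \cite[thm.\ 3.1]{JL}.) We are free to enlarge $K$ and $S$. If $a$ is periodic, then $O^-$ is the union of a cycle and the backward orbits of finitely many nonperiodic points. So theorem~\ref{thm:main} and \ref{subsec:special} cover all cases except the one where $f$ is special and $a$ is preperiodic. There, every nonexceptional point of $O^-$ is the image under $u$ of a torsion point, and $b=u(P)$ for a point $P$ of infinite order. Enlarge $S$ so that $u$ extends over the $S$-integers. If $u(Q)$ is $S$-integral relative to $b$, then $Q$ is $S$-integral relative to $P$. By the theorem of Baker--Ih--Rumely \cite{BIR}, only finitely many torsion points $Q$ have this property.

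(2): The pair $(f,a)$ is eventually stable, by theorem~\ref{thm:main} or \ref{subsec:special}. So for $x\in f^{-n}(a)$, we have $[K(x):K]\gg d^n$, while $\hh(x)=d^{-n}\hh(a)>0$.
\qed

\section{Further questions}

\subsection{} \emph{Uniformity.}
Our bound on the number of factors comes from compactness, and it depends on $a$ in a way we do not control. Some dependence is necessary, as one sees by taking $a=f^m(b)$ with $m$ large. For points which are not preperiodic, the dynamical Lehmer conjecture predicts a bound linear in $\hh(a)$.
\begin{enumerate}
\item[(Q2)] Under the hypotheses of theorem~\ref{thm:main}, can the number of factors be bounded effectively in terms of $f$, $K$, and $\hh(a)$?
\end{enumerate}

\subsection{} \emph{Vanishing of periods.}
Proposition~\ref{pro:nonvanishing} concerns almost all conjugates of a branch. For $f=x^p$ and $|a|=1$, the equality $\wp(\bx)=a$ forces $a$ to be a root of unity, and one might hope for a comparable statement about individual branches in general.
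\begin{enumerate}
\item[(Q3)] Let $f$ be nonspecial with $\chi_v<0$, and let $a\in\PP(K)$ be nonperiodic. Are there only finitely many contracting branches over $a$ with period $a$?
\end{enumerate}

\end{document}
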